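\documentclass[journal,onecolumn]{IEEEtran}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcounter{claim}
\renewcommand{\theclaim}{\Alph{claim}}
\newenvironment{claim}{\refstepcounter{claim}%
\par\medskip\par\noindent{\it Claim~\theclaim.~}~\rm}{\par\smallskip\par}
\newenvironment{subproof}{\par\noindent{\sl Proof of Claim~\theclaim.~}}%
{$\,\triangleleft$\par\medskip\par}

\newcommand{\mean}{\mathsf{E}}
\newcommand{\prob}[1]{\mathsf{P}[#1]}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Bin}{\mathrm{Bin}}

\begin{document}

\title{Asymptotically perfect covering insertion codes\\ and the Tur\'an density}
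\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every fixed $R$, the smallest covering $R$-insertion code of length $r$
meets the volume lower bound up to a factor of $1+o(1)$ as $r\to\infty$, uniformly over all
finite alphabets. In particular, the optimal density of covering single-insertion codes over
large alphabets, which equals the Tur\'an density $t(r+1,r)$, is $(1+o(1))/r$.
This improves the upper bound $4.911/(r+1)$ of Pikhurko, Verbitsky, and Zhukovskii (2025) and
the later bound $4/(r+2)$ of Gao, Kuang, Pikhurko, and Wang (2026) to the best possible constant.
More generally, $t(r+R,r)=(1+o(1))/\binom{r+R}{R}$ for every fixed~$R$.

The codes are built by a semi-random process, which is guided by linear dependencies over a finite field.
\end{abstract}

\section{Introduction}

Write $[n]=\{1,\ldots,n\}$ and let $r$ and $R$ be positive integers.
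A sequence $x\in[n]^r$ \emph{covers} a sequence $y\in[n]^{r+R}$ if deleting some $R$ symbols of $y$
leaves $x$. The \emph{density} of a set $C\subseteq[n]^r$ is $|C|/n^r$.

\begin{definition}
A \emph{covering $R$-insertion code} of length $r$ over $[n]$ is a set $C\subseteq[n]^r$ such that each
$y\in[n]^{r+R}$ is covered by a member of $C$. We write $S(n,r+R,r)$ for the least size of such a code.
\end{definition}

The number of sequences covered by $x\in[n]^r$ does not depend on $x$ and equals
$$
V(n,r,R)=\sum_{i=0}^R\binom{r+R}{i}(n-1)^i
$$
(see Lemma~\ref{lem:volume}). This gives the \emph{volume bound}
\begin{equation}\label{eq:volume}
S(n,r+R,r)\ge\frac{n^{r+R}}{V(n,r,R)}.
\end{equation}
Lenz, Rashtchian, Siegel, and Yaakobi \cite{LenzRSY21} showed that \eqref{eq:volume} is tight up to
a factor of $7$ for $R=1$, and up to a factor of $O(R\log R)$ for every fixed $R\ge2$.

Pikhurko, Verbitsky, and Zhukovskii \cite{PVZ} studied the optimal density over large alphabets,
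$s(k,r)=\lim_{n\to\infty}S(n,k,r)/n^r$. Their main theorem places $s(r+1,r)$ between $1/r$ and $4.911/(r+1)$
for all large $r$. In the appendix to the revised version of their paper, they prove that
\begin{equation}\label{eq:s=t}
s(k,r)=t(k,r)\quad\text{for all }k>r,
\end{equation}
where $t(k,r)$ is the Tur\'an density, whose definition is recalled in Section~\ref{s:Turan}.
Thus the two quantities share all known bounds.

The lower bound $t(r+1,r)\ge1/r$ is classical \cite{Decaen83}, and its refinements \cite{ChungL99,LuZ09}
affect only lower-order terms; see also \cite{XieSG26} for codes with $R\ge2$.
Upper bounds of order $(\ln r)/r$, such as that of Frankl and R\"odl \cite{FranklR85}, were long
the best available, and de Caen \cite{Decaen94} conjectured that $r\cdot t(r+1,r)\to\infty$.
Pikhurko \cite{Pikhurko25} refuted this conjecture, and the constant $4.911$ comes from his work.
The best bound so far is due to Gao, Kuang, Pikhurko, and Wang \cite{GKPW26}, who proved that
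\begin{equation}\label{eq:GKPW}
t(r+1,r)\le\frac4{r+2}.
\end{equation}
For fixed $R\ge2$, the best known upper bounds on $\limsup_{r\to\infty}\binom{r+R}{R}\,t(r+R,r)$ are $8$
for $R=2$ \cite{GKPW26} and constants growing as $(1+o(1))R\ln R$ for larger $R$ \cite{Pikhurko25}.

We show that all these constants can be replaced by $1$, and that this holds over every alphabet.

\begin{theorem}\label{thm:main}
Fix $R\ge1$ and let $\gamma=\frac1{(R+1)(4R+6)}$. For all $n\ge2$ and $r\ge2$,
$$
\frac{n^{r+R}}{V(n,r,R)}\le S(n,r+R,r)\le\bigl(1+O((\ln r)^{-\gamma})\bigr)\frac{n^{r+R}}{V(n,r,R)},
$$
where the implicit constant depends only on $R$. In particular,
$$
\frac1r\le s(r+1,r)=t(r+1,r)\le\frac{1+O((\ln r)^{-1/20})}{r}.
$$
\end{theorem}

The idea of the proof is as follows. A random code of the optimal density leaves a constant fraction
of the sequences uncovered. One would like to choose codewords in many small rounds, as in R\"odl's
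nibble \cite{Rodl85}, each time taking only those that mostly cover new sequences.
The obstacle is that a codeword covers too many sequences for this to be likely.
We cut sequences into $m$ blocks, with $m$ growing very slowly, and group the sequences covered by a
codeword according to the blocks that receive the insertions. The process is arranged so that its past
\emph{does not depend on the contents of these blocks}. A codeword then has to pass at most $m^R$ tests,
one for each group, while each sequence has about $(r/m)^R$ candidates for covering it in each round.
In this regime the nibble works.

To arrange this, we need a small supply of blocks whose contents are set aside for later rounds, and
almost all sequences covered by a given codeword must agree on what this supply is. We obtain it from the zero
coefficients in the unique linear dependency of a family of random vectors. Linear independence over
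finite fields was applied to Tur\'an problems by Ellis, Ivan, and Leader \cite{EIL24}. Closest to our use
is the work of Pikhurko, Yang, and Zhu \cite{PYZ26}, who consider unique dependencies and their zero
coefficients in order to construct $r$-graphs with \emph{few} edges on any $r+1$ vertices.
Two auxiliary steps are also adapted from earlier work. The passage from almost covering codes to
covering codes uses the product recursion of \cite{CooperEK02,KSV03,LenzRSY21,Pikhurko25}, and the
rule for cutting sequences is the winnowing (or minimizer) rule of~\cite{SchleimerWA03}.

In Section~\ref{s:prel} we show that it suffices to cover almost all sequences.
Section~\ref{s:blocks} reduces this task to Theorem~\ref{thm:arrays}, a statement about sequences
that are already cut into blocks. The linear algebra is in Section~\ref{s:free}, and
Theorem~\ref{thm:arrays} is proved in Section~\ref{s:nibble}. Section~\ref{s:Turan} gives the
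consequences for Tur\'an systems and for asymmetric covering codes.

\section{Preliminary lemmas}\label{s:prel}

From now on, $R$ is fixed and $n\ge2$ is arbitrary. Implicit constants depend only on $R$, and $r$ is assumed
to be large in terms of $R$ alone. We set
$$
\sigma=\sigma(n,r)=\frac{R!}{((1-1/n)\,r)^R}
\qquad\text{and}\qquad
L=L(r)=\bigl\lfloor(\ln r)^{1/(4R+6)}\bigr\rfloor.
$$
The first lemma is well known; see, e.g., \cite{LenzRSY21}.

\begin{lemma}\label{lem:volume}
Each $x\in[n]^r$ covers exactly $V(n,r,R)$ sequences. Moreover, $n^R/V(n,r,R)=(1+O(1/r))\,\sigma$.
\end{lemma}

\begin{proof}
Read a uniformly random $y\in[n]^{r+R}$ from left to right, matching the symbols of $x$ greedily.
Each symbol of $y$ is the next one needed with probability $1/n$. Hence $x$ covers $y$ with probability
$\prob{\Bin(r+R,1/n)\ge r}=V(n,r,R)/n^{r+R}$. For the second statement, note that the term with $i=R$ in $V(n,r,R)$ is
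$(1+O(1/r))\,r^R(n-1)^R/R!$, and each of the other terms is $O(r^{R-1}(n-1)^R)$.
\end{proof}

\begin{lemma}\label{lem:complete}
Suppose that, for all large $r$ and all $n\ge2$, there is a random set $C\subseteq[n]^r$ such that
\begin{enumerate}[\rm(i)]
\item the expected density of $C$ is at most $(1+O(1/L))\,\sigma$, and
\item the expected density of the set $U\subseteq[n]^{r+R}$ of sequences not covered by $C$ is $O(1/L)$.
\end{enumerate}
Then Theorem~\ref{thm:main} holds.
\end{lemma}

\begin{proof}
For $r\ge1$, let
$$
f(r)=\sup_{n\ge2}\frac{S(n,r+R,r)}{n^r\,\sigma(n,r)},
$$
and note that $f(r)\le r^R$. Write $r=r_1+r_2+R$ with $r_1$ large and $r_2\ge1$. Let $C\subseteq[n]^{r_1}$
and $U\subseteq[n]^{r_1+R}$ be given by the assumption, and let $C'\subseteq[n]^{r_2}$ be a smallest
covering $R$-insertion code. Then
$$
\bigl(C\times[n]^{r_2+R}\bigr)\cup\bigl(U\times C'\bigr)\subseteq[n]^r
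$$
is a covering $R$-insertion code. Indeed, a sequence of length $r+R$ is covered by the second set if its
prefix of length $r_1+R$ lies in $U$, and by the first set otherwise. Taking the expected density of this code, we get
\begin{equation}\label{eq:rec}
f(r)\le\Bigl(1+O\Bigl(\frac1{L(r_1)}\Bigr)\Bigr)\Bigl(\frac r{r_1}\Bigr)^R
+O\Bigl(\frac1{L(r_1)}\Bigr)\Bigl(\frac r{r_2}\Bigr)^Rf(r_2).
\end{equation}
With $r_2=\lfloor r/2\rfloor$, this gives $f(r)\le O(1)+\frac12f(\lfloor r/2\rfloor)$ for all large $r$,
so $f$ is bounded. Now apply \eqref{eq:rec} with $r_2=\lceil\delta r\rceil$, where $\delta=L(r)^{-1/(R+1)}$.
Since $L(r_1)\ge L(r)/2$, we obtain
$$
f(r)\le1+O(\delta)+O\bigl(\delta^{-R}/L(r)\bigr)=1+O(\delta)=1+O((\ln r)^{-\gamma}).
$$
Together with Lemma~\ref{lem:volume}, this proves the bounds on $S(n,r+R,r)$. The statement about
$s(r+1,r)$ follows by letting $n\to\infty$ and using \eqref{eq:s=t} and the bound $t(r+1,r)\ge1/r$.
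\end{proof}

\section{Block reformulation}\label{s:blocks}

Let
\begin{equation}\label{eq:param}
m=L^4,\qquad K=\frac{(1-1/n)\,r}{m},\qquad D=K^R,\qquad\text{so that}\quad\sigma=\frac{R!}{m^RD}.
\end{equation}
Note that $m=r^{o(1)}$ and $K\ge r/(2m)$.

An \emph{array} is an $m$-tuple $\bx=(x_1,\ldots,x_m)$ of sequences over $[n]$, called its \emph{blocks}.
We refer to blocks by their indices. The \emph{shape} of an array is the vector of the lengths of its blocks.
An array, or a shape, is \emph{short} if the lengths add up to $r$, and \emph{long} if they add up to $r+R$.
For an $R$-element set $J\subseteq[m]$, a \emph{$J$-deletion} of a long array is a short array obtained by deleting
one symbol from each block in~$J$.

A \emph{run} in a sequence is a maximal interval of equal symbols. The number of different sequences that can be obtained
by deleting one symbol is exactly the number of runs. We call a block \emph{regular} if its number of runs differs from $K$
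by at most $r^{2/3}$. Thus, if the blocks in $J$ are regular, then the number of $J$-deletions is
\begin{equation}\label{eq:degree}
(1+O(mr^{-1/3}))\,D.
\end{equation}

\begin{theorem}\label{thm:arrays}
There is a random set $\cC$ of short arrays with the following properties.
\begin{enumerate}[\rm(a)]
\item If all blocks of a short array $\bx$ have length at least $2$, then $\prob{\bx\in\cC}\le(1+O(1/L))\,\sigma$.
\item If all blocks of a long array $\by$ are regular, then, with probability $1-O(1/L)$, the set $\cC$ contains
a $J$-deletion of $\by$ for some~$J$.
\end{enumerate}
\end{theorem}

To apply this theorem, we need a rule for cutting sequences into blocks that commutes with most deletions.

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:arrays}]
Let $B=\lfloor r/m\rfloor$ and $h=\lceil\sqrt r\,\rceil$. Choose a uniformly random linear order on $[n]^h$,
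independently of $\cC$. By the \emph{substring at $i$} of a sequence we mean its $h$ consecutive symbols starting
at position $i$. Given a sequence $x$ of length $r$ or $r+R$, for each $g\in[m-1]$ find the position
$i\in\{gB+1,\ldots,gB+h\}$ with the least substring (the leftmost one in case of a tie), and cut $x$ just before it.
This produces an array $\Phi(x)$, all of whose blocks have length $B+O(h)$. Define
$$
C=\{x\in[n]^r:\Phi(x)\in\cC\}.
$$
We check the conditions of Lemma~\ref{lem:complete}. Condition (i) is immediate from (a).

Call $y\in[n]^{r+R}$ \emph{good} if all blocks of $\Phi(y)$ are regular and, for every $g\in[m-1]$, the substrings
at $gB+1,\ldots,gB+h+R$ are distinct, with the least of them at a position in $\{gB+R+1,\ldots,gB+h\}$.

\begin{claim}\label{cl:good}
A uniformly random $y$ is good with probability $1-O(mr^{-1/3})$.
\end{claim}

\begin{subproof}
Substrings at two given positions are equal with probability $n^{-h}\le2^{-h}$. If the $h+R$ substrings
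associated with $g$ are distinct, then each of them is equally likely to be the least one. Hence the condition on substrings
fails with probability at most $m\bigl((h+R)^22^{-h}+2R/(h+R)\bigr)=O(mr^{-1/2})$.

Block $g$ of $\Phi(y)$ differs from the segment of $y$ in positions $(g-1)B+1,\ldots,gB$ only by $O(h)$
symbols at its ends. The number of runs in this segment is distributed as $1+\Bin(B-1,1-1/n)$, with mean $K+O(1)$
and variance at most $r$. By Chebyshev's inequality, the block fails to be regular with probability $O(r^{-1/3})$.
\end{subproof}

Let $I_g=\{gB+1,\ldots,gB+2h+R\}$ and $I=I_1\cup\cdots\cup I_{m-1}$.

\begin{claim}\label{cl:commute}
If $y$ is good and $x$ is obtained from $y$ by deleting $R$ positions outside $I$, then $\Phi(x)$ is obtained
from $\Phi(y)$ by deleting the same symbols.
\end{claim}

\begin{subproof}
Suppose that exactly $j$ of the deleted positions precede $I_g$. The substrings of $x$ that are compared in making the $g$-th cut
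are the substrings of $y$ at $gB+j+1,\ldots,gB+j+h$. As $0\le j\le R$, this range contains
$\{gB+R+1,\ldots,gB+h\}$ and is contained in $\{gB+1,\ldots,gB+h+R\}$. Therefore the $g$-th cut is made before the same symbol in $x$ and in~$y$.
\end{subproof}

Fix the linear order and a good $y$. Call an array \emph{exceptional} if it arises from $\Phi(y)$ by deleting $R$ positions
of which at least one is in $I$. There are $O(mhr^{R-1})$ exceptional arrays. By (a), the probability that $\cC$ contains one of them
is $O(mhr^{R-1}\sigma)=O(mr^{-1/2})$. Together with (b), this shows that, with probability $1-O(1/L)$, the set $\cC$ contains
a $J$-deletion of $\Phi(y)$ that is not exceptional. By Claim~\ref{cl:commute}, this array equals $\Phi(x)$ for a sequence $x$
covering $y$, and then $x\in C$. In view of Claim~\ref{cl:good}, Condition (ii) follows.
\end{proof}

\section{Free blocks}\label{s:free}

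In this section we work only with shapes. Fix a prime $q$ with $L\le q\le2L$, and let
$$
\ell=L^2,
$$
which will be the number of rounds. For all $g\in[m]$ and $i\in[r+R]$, choose independent uniformly random vectors
$w_{g,i}\in\mathbb F_q^{\,r+R-1}$. With a short or long shape $a=(a_1,\ldots,a_m)$ we associate the family of all $w_{g,i}$
with $i\le a_g$. A \emph{dependency} of $a$ is a non-zero tuple of coefficients $(\lambda_{g,i})_{g\in[m],\,i\le a_g}$ such that
$\sum\lambda_{g,i}w_{g,i}=0$.

\begin{definition}
A shape $a$ is \emph{simple} if it has exactly one dependency $(\lambda_{g,i})$ up to a scalar factor.
In this case, block $g$ is \emph{free} if $a_g\ge2$, $\lambda_{g,a_g}=0$, and $\lambda_{g,a_g-1}\ne0$.
The set of free blocks is denoted by $F(a)$.
\end{definition}

Let $\one_J\in\{0,1\}^m$ be the characteristic vector of $J\subseteq[m]$.

\begin{lemma}\label{lem:free}
If $a$ is a simple long shape and $J$ is an $R$-element subset of $F(a)$, then the short shape $a-\one_J$ is simple and
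$F(a-\one_J)=F(a)\setminus J$.
\end{lemma}

\begin{proof}
The dependency of $a$ does not involve the $R$ removed vectors, so it remains a dependency of $a-\one_J$. It is still unique,
because every dependency of $a-\one_J$ extends by zeros to a dependency of $a$. For $g\in J$, the last remaining vector
of block $g$ has a non-zero coefficient, so this block is no longer free. The other blocks are unaffected.
\end{proof}

Given a simple short shape $b$, we call an $R$-element set $J\subseteq[m]$ a \emph{direction} of $b$ if $b+\one_J$ is simple and
$J\subseteq F(b+\one_J)$. By Lemma~\ref{lem:free}, every direction $J$ of $b$ satisfies
\begin{equation}\label{eq:direction}
J\cap F(b)=\emptyset\qquad\text{and}\qquad F(b+\one_J)=F(b)\cup J.
\end{equation}
This is the agreement mentioned in the introduction: the free blocks other than those receiving the insertions are the same in all directions.

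\begin{lemma}\label{lem:shapes}
Let $a$ be a long shape and $b$ be a short shape, both with all entries at least $2$.
\begin{enumerate}[\rm(i)]
\item With probability $1-O(1/L)$, the shape $a$ is simple and $|F(a)|\ge R\ell$.
\item Let $\xi(b)=1/\binom{|F(b)|+R}{R}$ if $b$ is simple, and $\xi(b)=0$ otherwise. Then
$\mean\,\xi(b)\le(1+O(1/L))\,R!/m^R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider either of the two shapes, and let $N\in\{r,r+R\}$ be the number of its vectors. The distribution of the matrix with these
columns is invariant under right multiplication by invertible $N\times N$ matrices. Hence, given that the shape is simple, its kernel is a uniformly
random line in $\mathbb F_q^N$. For a uniformly random $\lambda\in\mathbb F_q^N$, the number of blocks whose last coefficient is zero and whose
last but one is non-zero is distributed as
$$
Y\sim\Bin(m,p),\qquad\text{where }p=\frac{q-1}{q^2}\ge\frac1{4L}.
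$$
Conditioning on $\lambda\ne0$ increases the expectation of a non-negative function by a factor of at most $(1-q^{-N})^{-1}$.

(i) The shape $a$ is simple exactly when its $r+R$ vectors span $\mathbb F_q^{\,r+R-1}$. By the union bound over hyperplanes, this fails with probability at most
$$
\frac{q^{r+R-1}-1}{q-1}\,q^{-(r+R)}\le\frac1{q(q-1)}.
$$
Furthermore, $mp\ge L^3/4\ge2R\ell$, so $\prob{Y<R\ell}\le4/(mp)=O(L^{-3})$ by Chebyshev's inequality.

(ii) By the union bound over lines in $\mathbb F_q^r$, the shape $b$ has a dependency with probability at most
$$
\frac{q^r-1}{q-1}\,q^{-(r+R-1)}=(1-q^{-r})\,\frac{q^{1-R}}{q-1}.
$$
The identity $\binom mi/\binom{i+R}{R}=\binom{m+R}{i+R}/\binom{m+R}{R}$ gives
$$
\mean\,\frac1{\binom{Y+R}{R}}=\frac1{\binom{m+R}{R}}\sum_{i=0}^m\binom{m+R}{i+R}p^i(1-p)^{m-i}
\le\frac1{p^R\binom{m+R}{R}}\le\frac{R!}{p^Rm^R}.
$$
Consequently,
$$
\mean\,\xi(b)\le\frac{q^{1-R}}{q-1}\cdot\frac{R!}{p^Rm^R}=\Bigl(\frac q{q-1}\Bigr)^{R+1}\frac{R!}{m^R},
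$$
which is the required bound because $q\ge L$.
\end{proof}

\section{An almost perfect code}\label{s:nibble}

We now prove Theorem~\ref{thm:arrays}. Until the very end of the section, the vectors $w_{g,i}$ are fixed, and all estimates are uniform in them.

Informally, a long array tries to get covered in $\ell$ rounds. In each round it uncovers the contents of $R$ of its free blocks
and looks for a codeword among the deletions in these blocks. Free blocks that have not yet been used stay hidden.

\paragraph{Cells, vertices, and edges}
To \emph{mask} a block means to replace each of its symbols by $*$; this does not change the shape.
Let $a$ be a simple shape, short or long. A \emph{$j$-pattern} of shape $a$ is a tuple $(\bx;J_1,\ldots,J_j)$ such that
\begin{itemize}
\item $J_1,\ldots,J_j$ are pairwise disjoint $R$-element subsets of $F(a)$;
\item $\bx$ is an array of shape $a$ in which exactly the blocks in $F(a)\setminus(J_1\cup\cdots\cup J_j)$ are masked;
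\item the blocks of $\bx$ in $J_1\cup\cdots\cup J_j$ are regular.
\end{itemize}
An array \emph{matches} this pattern if it has shape $a$ and agrees with $\bx$ on all unmasked blocks.
An array of shape $a$ matches at most $N_j(|F(a)|)$ different $j$-patterns, where
$$
N_j(z)=\prod_{i=0}^{j-1}\binom{z-iR}{R}.
$$

For $0\le j\le\ell$, a \emph{cell} of level $j$ is a $j$-pattern whose shape $a$ is long and satisfies $|F(a)|\ge R\ell$.
Its \emph{width} is $|F(a)|$. Cells of level $0$ are called \emph{roots}. The root \emph{of} a cell is obtained by masking all its free blocks
and dropping the sets $J_1,\ldots,J_j$.

For $1\le j\le\ell$, a \emph{vertex} of level $j$ is a pair $(c,J)$, where $c$ is a cell of level $j-1$ and $J$ is a set of $R$ masked blocks of $c$.
It inherits its shape, width, and root from~$c$.

For $1\le j\le\ell$, an \emph{edge} of level $j$ is a $(j-1)$-pattern $e$ whose shape $b$ is short and satisfies $|F(b)|+R\ge R\ell$.
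Its \emph{width} is $|F(b)|+R$. Let $J$ be a direction of $b$. If we lengthen each block of $e$ in $J$ by one and mask it, then, by \eqref{eq:direction},
we obtain a cell $c$ of level $j-1$ with the same width as $e$. We set $e[J]=(c,J)$ and call these the \emph{vertices of $e$}.
Their number $d(e)$ is the number of directions of $b$, so $d(e)\le m^R$. They have different shapes and hence different roots.

Finally, let $c=(\by;J_1,\ldots,J_j)$ be a cell of level $j\ge1$. Masking the blocks in $J_j$ and dropping $J_j$ gives a cell $c^-$ of level $j-1$.
We define
$$
v(c)=(c^-,J_j)\qquad\text{and}\qquad
E(c)=\{(\bx;J_1,\ldots,J_{j-1}):\bx\text{ is a $J_j$-deletion of }\by\}.
$$
By Lemma~\ref{lem:free}, the members of $E(c)$ are edges of level $j$. They all have the same shape, $J_j$ is a direction of this shape, and
$e[J_j]=v(c)$ for every $e\in E(c)$. The other vertices of $e$ will be called its \emph{side vertices} (with respect to $c$).
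By \eqref{eq:degree},
\begin{equation}\label{eq:Ec}
|E(c)|=(1+O(mr^{-1/3}))\,D\le2D.
\end{equation}
The next lemma plays the role of the small codegree condition in the nibble.

\begin{lemma}\label{lem:codegree}
For every cell $c$ of level $j\ge1$ and every root $\rho$, at most $4D/K$ edges in $E(c)$ have a side vertex with root~$\rho$.
\end{lemma}

\begin{proof}
Let $c=(\by;J_1,\ldots,J_j)$, and let $b$ be the shape of the edges in $E(c)$. If a side vertex $e[J]$ has root $\rho$, then $\rho$ has shape $b+\one_J$.
Thus $J$ is determined by $\rho$, and $J\ne J_j$. Fix $g\in J_j\setminus J$. By \eqref{eq:direction}, we have $g\notin F(b)\cup J=F(b+\one_J)$.
Hence block $g$ is unmasked in $\rho$, and it coincides with block $g$ of $e$. So $\rho$ prescribes the result of the deletion in block $g$ of $\by$.
This block is regular and so has at least $K/2$ different deletions. It follows that at most $2|E(c)|/K\le4D/K$ edges qualify.
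\end{proof}

\paragraph{The random process}
Let
$$
\theta=\frac1L,\qquad u_j(z)=\frac{\exp(-(j-1)\theta)}{N_j(z)},\qquad\beta=\exp\bigl(L^{4R+3}\bigr).
$$
For $1\le j\le\ell$ and $R\ell\le z\le m$, we have $N_j(z)\le m^{R\ell}$ and $u_j(z)\ge\exp(-L)\,m^{-R\ell}\ge\exp(-L^3)$. Therefore,
\begin{equation}\label{eq:beta}
m^R\le\beta,\qquad N_j(z)\le\beta,\qquad u_j(z)^{-d}\le\beta\ \text{ for }0\le d\le m^R,\qquad\beta^\ell\le r^{1/L}.
\end{equation}
The last inequality holds because $L^{4R+6}\le\ln r$.

Declare all roots \emph{alive}. For $j=1,\ldots,\ell$, round $j$ consists of three steps, in which all random choices are independent.
\begin{enumerate}[1.]
\item Each cell of level $j-1$ picks a uniformly random set of $R$ of its masked blocks. A vertex $(c,J)$ of level $j$ is \emph{open}
if $c$ is alive and has picked~$J$.
\item Each edge $e$ of level $j$ is \emph{activated} with probability
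$$
\pi(e)=\frac{\theta\,u_j(z)^{1-d(e)}}{D},
$$
where $z$ is the width of $e$. By \eqref{eq:beta}, we have $\pi(e)\le\beta/D<1$. An edge is \emph{accepted} if it is activated and all its vertices are open.
\item A cell $c$ of level $j$ is \emph{alive} if $v(c)$ is open and no edge in $E(c)$ is accepted.
\end{enumerate}
We define $\cC$ to be the set of all short arrays that match an accepted edge of some level.

\paragraph{Near independence}
Set $\varepsilon_j=\beta^{5j}r^{-1/3}$. By \eqref{eq:beta},
\begin{equation}\label{eq:eps}
\beta^3\varepsilon_\ell\le r^{-1/4}.
\end{equation}
We say that events $A_1,\ldots,A_\nu$ are \emph{$\varepsilon$-independent with probabilities $p_1,\ldots,p_\nu$} if the joint law of their indicators is
within total variation distance $\varepsilon$ of the law of independent Bernoulli variables with means $p_1,\ldots,p_\nu$.

\begin{lemma}\label{lem:indep}
The following holds for every $\nu\ge1$.
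\begin{enumerate}[\rm(i)]
\item Let $0\le j\le\ell$, and let $c_1,\ldots,c_\nu$ be cells of level $j$ with pairwise different roots and with widths $z_1,\ldots,z_\nu$.
Then the events ``$c_i$ is alive'' are $\nu^2\varepsilon_j$-independent with probabilities $\exp(-j\theta)/N_j(z_i)$.
\item Let $1\le j\le\ell$, and let $v_1,\ldots,v_\nu$ be vertices of level $j$ with pairwise different roots and with widths $z_1,\ldots,z_\nu$.
Then the events ``$v_i$ is open'' are $\nu^2\varepsilon_{j-1}$-independent with probabilities $u_j(z_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $j$, for all $\nu$ simultaneously. Part (i) is trivial for $j=0$. Part (i) for $j-1$ implies Part (ii) for $j$, because different cells make
their picks independently of each other and of the earlier rounds, and a cell of level $j-1$ and width $z$ has
$\binom{z-(j-1)R}{R}=N_j(z)/N_{j-1}(z)$ options. It remains to derive Part (i) for $j\ge1$ from Part (ii) for~$j$.

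Let $\rho_i$ be the root of $c_i$, let $v_i=v(c_i)$, and let $u_i=u_j(z_i)$. All edges in $E(c_i)$ have the same number $d_i$ of vertices and the same
activation probability $\pi_i=\theta u_i^{1-d_i}/D$. Let $E_i$ consist of those edges in $E(c_i)$ that have no side vertex with root in
$\{\rho_1,\ldots,\rho_\nu\}$. By Lemma~\ref{lem:codegree},
\begin{equation}\label{eq:removed}
|E(c_i)\setminus E_i|\le4\nu D/K.
\end{equation}
The sets $E_1,\ldots,E_\nu$ are pairwise disjoint, since an edge in $E(c_i)\cap E(c_{i'})$ with $i'\ne i$ has $v_{i'}$ as a side vertex with respect to $c_i$.
For an edge in $E_i$, side vertices are always taken with respect to~$c_i$.

Let $M_i$ be the set of activated edges in $E_i$, and let $M=(M_1,\ldots,M_\nu)$. Let $A_i$ be the event that $v_i$ is open and no edge in $M_i$
has all its side vertices open. The cell $c_i$ is alive exactly when $A_i$ occurs, provided that no edge in $E(c_i)\setminus E_i$ is activated.
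By \eqref{eq:removed}, this proviso fails for some $i$ with probability at most
\begin{equation}\label{eq:err1}
\nu\cdot\frac{4\nu D}K\cdot\frac\beta D=\frac{4\nu^2\beta}K.
\end{equation}

Call $M$ \emph{separated} if no two different edges in $M_1\cup\cdots\cup M_\nu$ have side vertices with a common root.
There are at most $2\nu D$ edges in $E_1\cup\cdots\cup E_\nu$, each with at most $\beta$ side vertices. By Lemma~\ref{lem:codegree},
any given root occurs as the root of a side vertex for at most $4\nu D/K$ of these edges. Hence $M$ fails to be separated with probability at most
\begin{equation}\label{eq:err2}
2\nu D\cdot\beta\cdot\frac{4\nu D}K\cdot\Bigl(\frac\beta D\Bigr)^2=\frac{8\nu^2\beta^3}K.
\end{equation}

For every value of $M$, let $Q_M$ be the law of $\nu$ independent Bernoulli variables with means $u_i(1-u_i^{d_i-1})^{|M_i|}$.
Condition on a separated $M$. The vertices $v_1,\ldots,v_\nu$ and the side vertices of the edges in $M_1\cup\cdots\cup M_\nu$ have pairwise
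different roots, and their number is at most
$$
\nu'=\nu+\beta\,(|M_1|+\cdots+|M_\nu|).
$$
Which of them are open is decided before Step~2 of round $j$, independently of $M$. The side vertices of an edge in $M_i$ have width $z_i$.
Therefore, by Part (ii), the conditional law of the indicators of $A_1,\ldots,A_\nu$ is within distance $(\nu')^2\varepsilon_{j-1}$ of $Q_M$.

We now average over $M$. The variables $|M_i|\sim\Bin(|E_i|,\pi_i)$ are independent and have means at most $2\beta$.
Thus $\mean|M_i|^2\le9\beta^2$ and, by Minkowski's inequality,
\begin{equation}\label{eq:err3}
\mean(\nu')^2\le(\nu+3\nu\beta^2)^2\le16\nu^2\beta^4.
\end{equation}
The independence of the $|M_i|$ also shows that the average of $Q_M$ over all $M$ is the law of independent Bernoulli variables with means
\begin{equation}\label{eq:err4}
u_i\bigl(1-\pi_iu_i^{d_i-1}\bigr)^{|E_i|}=u_i\Bigl(1-\frac\theta D\Bigr)^{|E_i|}
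=u_i\exp(-\theta)+O\Bigl(mr^{-1/3}+\frac\nu K\Bigr),
\end{equation}
where we used \eqref{eq:Ec} and \eqref{eq:removed}. Here $u_i\exp(-\theta)=\exp(-j\theta)/N_j(z_i)$ is the probability claimed in Part (i).

Adding up the errors arising from \eqref{eq:err1}--\eqref{eq:err4}, and using $1/K\le r^{-1/3}\le\varepsilon_{j-1}$ and $m\le\beta$, we see that
the total variation distance in Part (i) is at most
$$
16\nu^2\beta^4\varepsilon_{j-1}+O\bigl(\nu^2\beta^3r^{-1/3}\bigr)\le\nu^2\beta^5\varepsilon_{j-1}=\nu^2\varepsilon_j.
$$
This completes the induction step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arrays}]
(a) Let $e$ be an edge of level $j$ and width $z$, and write $d=d(e)$ and $u=u_j(z)$. The vertices of $e$ have different roots, so
Lemma~\ref{lem:indep}(ii), \eqref{eq:beta}, and \eqref{eq:eps} give
$$
\prob{e\text{ is accepted}}\le\pi(e)\,(u^d+d^2\varepsilon_\ell)\le(1+r^{-1/4})\,\frac{\theta u}D.
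$$
Let $\bx$ be a short array of shape $b$, with all entries of $b$ at least $2$. It matches no edge unless $b$ is simple and $z=|F(b)|+R\ge R\ell$.
In that case it matches at most $N_{j-1}(z-R)=N_j(z)/\binom zR$ edges of level $j$, all of width $z$. Hence, for fixed vectors $w_{g,i}$,
$$
\prob{\bx\in\cC}\le\frac{1+r^{-1/4}}{D\binom zR}\sum_{j=1}^\ell\theta\exp(-(j-1)\theta)
\le\frac{1+r^{-1/4}}{D\binom zR}\cdot\frac\theta{1-\exp(-\theta)}.
$$
So in all cases this probability is at most $(1+O(1/L))\,\xi(b)/D$. Averaging over the vectors with the help of Lemma~\ref{lem:shapes}(ii), we obtain
$$
\prob{\bx\in\cC}\le(1+O(1/L))\,\frac{R!}{m^RD}=(1+O(1/L))\,\sigma.
$$

(b) Let $\by$ be a long array of shape $a$ with all blocks regular. By Lemma~\ref{lem:shapes}(i), at the cost of probability $O(1/L)$ we may fix the vectors so
that $a$ is simple and $z=|F(a)|\ge R\ell$. Let $c_0$ be the root matched by $\by$. For $j=1,\ldots,\ell$, let $J_j$ be the set picked by $c_{j-1}$, and let
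$c_j$ be the cell with sets $J_1,\ldots,J_j$ that is matched by $\by$. Then $v(c_j)=(c_{j-1},J_j)$.

Every edge in $E(c_j)$ is matched by a $J_j$-deletion of $\by$. Suppose that $\cC$ contains no $J$-deletion of $\by$ for any $J$. Then no edge in any $E(c_j)$
is accepted, and it follows by induction on $j$ that $c_0,c_1,\ldots,c_\ell$ are all alive. In particular, one of the $N_\ell(z)$ cells of level $\ell$ matched by $\by$ is alive.
By Lemma~\ref{lem:indep}(i) with $\nu=1$, this happens with probability at most
$$
N_\ell(z)\Bigl(\frac{\exp(-\ell\theta)}{N_\ell(z)}+\varepsilon_\ell\Bigr)\le\exp(-L)+\beta\varepsilon_\ell=O(1/L).
$$
This proves Theorem~\ref{thm:arrays}, and with it Theorem~\ref{thm:main}.
\end{proof}

\section{Tur\'an systems}\label{s:Turan}

For $n\ge k>r$, let $T(n,k,r)$ be the least size of a \emph{Tur\'an $(n,k,r)$-system}, that is, of a family of $r$-element subsets of $[n]$ having a member inside
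every $k$-element subset. By averaging, the ratio $T(n,k,r)/\binom nr$ is non-decreasing in $n$. It equals $1/\binom kr$ for $n=k$, and its limit is the
\emph{Tur\'an density} $t(k,r)$. Since $V(n,r,R)/n^R\to\binom{r+R}{R}$ as $n\to\infty$, Theorem~\ref{thm:main} and Equality \eqref{eq:s=t} determine
these numbers asymptotically.

\begin{corollary}\label{cor:Turan}
Fix $R\ge1$ and let $\gamma$ be as in Theorem~\ref{thm:main}. For all $r\ge2$ and $n\ge r+R$,
$$
\frac1{\binom{r+R}{R}}\le\frac{T(n,r+R,r)}{\binom nr}\le t(r+R,r)=s(r+R,r)\le\frac{1+O((\ln r)^{-\gamma})}{\binom{r+R}{R}}.
$$
In particular, $r\cdot t(r+1,r)\to1$ as $r\to\infty$.
\end{corollary}

A further consequence concerns the \emph{asymmetric binary covering codes} of Cooper, Ellis, and Kahng \cite{CooperEK02}.
Let $K^+(n,R)$ be the least size of a family of subsets of $[n]$ such that every subset of $[n]$ can be obtained from a member by removing at most $R$ elements.

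\begin{corollary}\label{cor:asym}
For every fixed $R\ge1$, we have $K^+(n,R)=(1+o(1))\,R!\,2^{n+R}/n^R$ as $n\to\infty$.
\end{corollary}

\begin{proof}
It is proved in \cite[Section~2]{GKPW26} that $K^+(n,R)\le(\mu+o(1))\,R!\,2^{n+R}/n^R$, where
$\mu=\limsup_{r\to\infty}\binom{r+R}{R}\,t(r+R,r)$. By Corollary~\ref{cor:Turan}, we have $\mu=1$.
Conversely, $(1-o(1))2^n$ subsets of $[n]$ have at most $n/2+n^{2/3}$ elements. They can only be obtained from members with at most $n/2+n^{2/3}+R$ elements,
and each such member accounts for at most $(1+o(1))(n/2)^R/R!$ subsets.
\end{proof}

We have not tried to optimize the exponent $\gamma$, and the true order of $t(r+1,r)-1/r$ remains open. For odd $r$, it is at least $(1-o(1))/r^2$
by \cite{ChungL99}, whereas our upper bound is $O(r^{-1}(\ln r)^{-1/20})$. Since Theorem~\ref{thm:main} is asymptotic, it does not replace \eqref{eq:GKPW}
for small $r$. It would also be interesting to know how fast $R$ may grow with $r$ before the volume bound ceases to be asymptotically tight.

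\end{document}
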